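\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cl}{\mathcal}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\nph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Idempotent multipliers of arbitrary norm]
{Idempotent Schur and Herz--Schur multipliers of arbitrary norm}
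\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an integer-valued Schur multiplier of norm at most $\gamma$ is a signed
sum of $\exp(O(\gamma^2\log^2(2\gamma)))$ contractive idempotent ones, improving the
bound $\exp(O(\gamma^4))$. The decomposition respects symmetries. It gives the same
bound in the Cohen--Host theorem for every locally compact group, and a quantitative
description of the idempotent central Herz--Schur multipliers of a dynamical system
without the assumption of contractivity. For groups of prime order we obtain the
optimal bound $\exp(O(\gamma))$, which settles the Littlewood problem modulo a prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An idempotent Schur multiplier on $X\times Y$ is the characteristic function of a set.
By the work of Livshits \cite{Liv} and of Katavolos and Paulsen \cite{KP}, it is
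contractive precisely when the set is \emph{blocky}, that is, a union of rectangles no
two of which share a row or a column. Katavolos and Paulsen asked whether every
idempotent is built from finitely many contractive ones.

The corresponding question for a locally compact group $G$ is older. The non-zero
contractive idempotents of the Fourier--Stieltjes algebra $B(G)$ correspond to open
cosets \cite{IS}, as do the non-zero contractive idempotent Herz--Schur multipliers
\cite{Stan}. Cohen \cite{Coh} and Host \cite{Hos} proved that every idempotent of $B(G)$
is a finite signed sum of characteristic functions of open cosets. Green and Sanders
\cite{GS} bounded the number of cosets in terms of the norm $\gamma$ for abelian groups,
and Sanders \cite{San11} did so for finite groups. Sanders later obtained the bounds
$\exp(\gamma^{4+o(1)})$ for finite abelian groups \cite{San20} and
$\exp(\gamma^{3+o(1)})$ for $\ZZ_2^n$ \cite{San19}.

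McKee, Pourshahami, Todorov and Turowska \cite{MPTT} placed both questions in the
setting of central multipliers of a dynamical system $(C_0(Z),G,\alpha)$. They showed
that a closed and open subset $V$ of the groupoid $Z\times G$ defines a
\emph{contractive} Herz--Schur multiplier if and only if $VV^{-1}V\subseteq V$
\cite[Theorem 5.3]{MPTT}, and gave similar descriptions of contractive idempotent
central Schur multipliers and convolution multipliers.

The question of Katavolos and Paulsen was answered in 2026 by Beke, Goh, Hatami, Jaffe
and Naylor \cite{BGHJN}, building on \cite{GH}. They proved that an idempotent of norm
at most $\gamma$ is a signed sum of $\exp(O(\gamma^6))$ contractive ones. Carenini
\cite{Car} lowered this to $\exp(O(\gamma^4))$ and proved an equivariant version, which
gives the same bound in the Cohen--Host theorem. The exponent $4$ also appears in the
revised version of \cite{BGHJN}, and is the best that we are aware of.

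In this paper we replace that bound by
\begin{equation}\label{eq_L}
L(\gamma)\le \exp\big(C\gamma^2\log^2(2\gamma)\big),\qquad \gamma\ge1,
\end{equation}
where $C$ is an absolute constant. We prove that $L(\gamma)$ terms suffice for
integer-valued Schur multipliers (Theorem \ref{th_schur}) and for integer-valued elements
of $B(G)$, for any locally compact group $G$ (Theorem \ref{th_host}). We also remove the
contractivity assumption from the results of \cite{MPTT} mentioned above. In
particular, if the action has amenable stabilisers, then $V$ defines a Herz--Schur
multiplier if and only if $\chi_V$ is a finite signed sum of characteristic functions of
sets $W$ with $WW^{-1}W\subseteq W$, and $L(\gamma)$ such sets suffice when the norm is
at most $\gamma$ (Theorem \ref{th_hs}).

The outline of the argument comes from \cite{BGHJN,Car}, and has its roots in
\cite{GS,GH}: if too many rows of a matrix are non-zero at a common point, then a
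suitable average of them splits one row into two shorter vectors. In \cite{BGHJN} the
average is only almost integer-valued. The error is multiplied by a constant at each of
about $\gamma^2$ steps, and this accounts for one factor $\gamma^2$ in the exponent. Our
new ingredient, Proposition \ref{p_mean}, removes the error. We enlarge the Hilbert
space of rows so that it becomes an algebra, and average with respect to a measure whose
Gaussian smoothing satisfies a Poincar\'e inequality. The average then lies close
\emph{in norm} to a function that is exactly integer-valued.

For groups, the best conceivable bound is $\exp(O(\gamma))$, as intervals in $\ZZ_p$
show. We do not reach it in general. We do prove it for groups of prime order, by a
separate argument based on determinants (Theorem \ref{th_prime}). In particular, every
set $E\subseteq\ZZ_p$ with $1\le|E|\le p/2$ satisfies
\begin{equation}\label{eq_litt}
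\|\chi_E\|_{B(\ZZ_p)}\ge c\log|E|,
\end{equation}
where $c>0$ is absolute. This is the analogue modulo a prime of Littlewood's conjecture,
which was proved for $\ZZ$ by Konyagin \cite{Kon} and by McGehee, Pigno and Smith
\cite{MPS}. The problem was studied by Green and Konyagin \cite{GK}. The estimate
\eqref{eq_litt} was known for very sparse sets \cite{KS}, while for sets of density
bounded below the best earlier bound known to us is $(\log p)^{1/2-o(1)}$, due to
Sanders \cite{San07}.

Section \ref{s_prel} collects the facts we need about kernels and multipliers. In
Section \ref{s_int} we prove a structure theorem for the integer-valued functions in a
reproducing kernel Hilbert space, and in Section \ref{s_idem} we apply it to Schur,
Herz--Schur and convolution multipliers. Section \ref{s_prime}, on groups of prime
order, can be read independently.

\section{Preliminaries}\label{s_prel}

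Logarithms are natural unless a base is shown. We say that a function is a
\emph{signed sum of $n$ sets} of a given kind if it equals
$\sum_{i=1}^n\epsilon_i\chi_{E_i}$, where $\epsilon_i\in\{-1,1\}$ and each $E_i$ is empty
or of that kind. Locally compact spaces and groups are second countable, except in
Theorem \ref{th_host}, where $G$ is arbitrary.

\subsection{General background}

A \emph{kernel} on a set $Y$ is a symmetric positive semi-definite function
$K:Y\times Y\to\RR$. We write $K\preceq K'$ if $K'-K$ is a kernel. Products and powers
are taken pointwise, and a product of kernels is a kernel. Let $\HH_K$ be the real
reproducing kernel Hilbert space of $K$, with norm $\|\cdot\|_K$, and let
$k_y=K(\cdot,y)$, so that $f(y)=\ip{f}{k_y}$. We use two facts from \cite{Aro}.
\begin{enumerate}[(K1)]
\item A function $f$ lies in $\HH_K$ with $\|f\|_K^2\le R$ if and only if
$f\otimes f\preceq RK$. Hence, if $K\preceq cK'$, then $\HH_K\subseteq\HH_{K'}$ and
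$\|f\|_{K'}^2\le c\|f\|_K^2$.
\item If $K(y,y')=\ip{b(y)}{b(y')}$ for vectors $b(y)$ in a real Hilbert space, then for
every vector $a$ the function $y\mapsto\ip{a}{b(y)}$ lies in $\HH_K$ and has norm at most
$\|a\|$.
\end{enumerate}
We call $K$ \emph{normalised} if $K(y,y)\le1$ for all $y$. In this case
$\|f\|_\infty\le\|f\|_K$, so distinct integer-valued elements of $\HH_K$ are at distance
at least $1$.

\subsection{Multipliers}

We follow the terminology of \cite{MPTT}; theorem numbers refer to its first arXiv
version.

\subsubsection{Schur multipliers}
Let $X$ and $Y$ be standard measure spaces, or arbitrary sets with counting measure.
The following is Grothendieck's characterisation (see \cite[Theorem 2.3]{MPTT}). We may
use a real Hilbert space by taking the real part of the inner product.

\begin{theorem}\label{th_gro}
A real-valued measurable function $\nph$ on $X\times Y$ is a Schur multiplier with
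$\|\nph\|_\Sch\le\gamma$ if and only if there are maps $a$ and $b$ into a real Hilbert
space such that $\|a(x)\|\le\gamma$, $\|b(y)\|\le1$ and
$\nph(x,y)=\ip{a(x)}{b(y)}$. For standard measure spaces, the Hilbert space is
separable, the maps are measurable and the identity holds almost everywhere.
\end{theorem}

For counting measures, $\|\nph\|_\Sch$ is the supremum of the norms of the finite
submatrices of $\nph$. A subset of $X\times Y$ is \emph{blocky} if it has the form
$\bigcup_i X_i\times Y_i$, with the $X_i$ pairwise disjoint and the $Y_i$ pairwise
disjoint. For standard measure spaces we require the union to be countable and the sets
to be measurable. The contractive idempotent Schur multipliers are the characteristic
functions of blocky sets \cite{Liv}, \cite[Theorem 10]{KP}. For counting measures, a set
is blocky if and only if it has the \emph{3-of-4 property}: if it contains three of the
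four points $(x_i,y_j)$, $i,j\in\{1,2\}$, then it contains the fourth
\cite[Lemma 2]{KP}.

\subsubsection{Central multipliers}
Let $G$ be a locally compact group acting on the right on a locally compact Hausdorff
space $Z$, and set $\alpha_t(f)(z)=f(zt)$. For a bounded continuous function
$\psi:Z\times G\to\CC$, let
\[
F_\psi(t)(f)(z)=\psi(z,t)f(z),\qquad \psi_z(s,t)=\psi(zt^{-1},ts^{-1}),
\]
where $f\in C_0(Z)$. Part (i) below is \cite[Theorem 3.6]{MPTT}. Part (ii) follows from
it and the transference theorem of \cite{MTT}, quoted as \cite[Theorem 2.5]{MPTT}.

\begin{theorem}\label{th_cent}
\begin{enumerate}[i.]
\item A bounded measurable function $\nph:X\times Y\times Z\to\CC$, continuous in the
$Z$-variable, is a central Schur $C_0(Z)$-multiplier if and only if the functions
$\nph_z=\nph(\cdot,\cdot,z)$ are Schur multipliers of uniformly bounded norm. In this
case $\|\nph\|_\Sch=\sup_z\|\nph_z\|_\Sch$.
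\item The map $F_\psi$ is a Herz--Schur $(C_0(Z),G,\alpha)$-multiplier if and only if the
functions $\psi_z$ are Schur multipliers of uniformly bounded norm with respect to Haar
measure. In this case $\|F_\psi\|_\HS=\sup_z\|\psi_z\|_\Sch$.
\end{enumerate}
\end{theorem}

\subsection{Preliminary results}

\begin{definition}
A normalised kernel $K$ will be called \emph{multiplicative} if $K^2\preceq2K$.
\end{definition}

\begin{lemma}\label{l_mult}
\begin{enumerate}[i.]
\item If $K_0$ is a normalised kernel, then $K=1-\sqrt{1-K_0}$ is a multiplicative kernel
and $K_0\preceq2K$.
\item Let $K$ be multiplicative, $j\ge1$ and $T\in\HH_K^{\otimes j}$. Then the function
$y\mapsto\ip{T}{k_y^{\otimes j}}$ lies in $\HH_K$ and has norm at most
$2^{(j-1)/2}\|T\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $[-1,1]$, the function $1-\sqrt{1-t}$ is a power series whose coefficients are
non-negative and have sum $1$. Thus $K$ is a normalised kernel. Both inequalities follow
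from the identity $2K=K_0+K^2$.

(ii) Since $K^{i-1}(2K-K^2)$ is a kernel for every $i\ge1$, we have
$K^j\preceq2^{j-1}K$. By (K2), the function has norm at most $\|T\|$ in $\HH_{K^j}$. Now
apply (K1).
\end{proof}

The next lemma reduces measurable multipliers to matrices. The reduction in part (i) is
also used in \cite{BGHJN}.

\begin{lemma}\label{l_red}
Let $\gamma\ge1$.
\begin{enumerate}[i.]
\item Let $\nph$ be an integer-valued Schur multiplier of norm at most $\gamma$ over
standard measure spaces. There exist measurable maps $i:X\to\NN$ and $j:Y\to\NN$, and a
Schur multiplier $\nph_0:\NN\times\NN\to\ZZ$ of norm at most $\gamma$, such that
$\nph(x,y)=\nph_0(i(x),j(y))$ almost everywhere.
\item A continuous function $\nph:G\times G\to\ZZ$ is a Schur multiplier of norm at most
$\gamma$ for Haar measure if and only if it is one for counting measure. In this case the
maps $a$ and $b$ in Theorem \ref{th_gro} can be chosen Borel, with
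$\nph(s,t)=\ip{a(s)}{b(t)}$ for all $s,t\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $a$ and $b$ as in Theorem \ref{th_gro}, and replace the measures by equivalent
probability measures. Let $A$ and $B$ be the supports of the distributions of $a$ and
$b$. The set of pairs of vectors with non-integer inner product is open and null, so it
does not meet $A\times B$. Partition $A$ into countably many Borel sets $A_i$ of diameter
less than $1$, and $B$ into countably many Borel sets $B_j$ of diameter less than
$1/\gamma$. The inner product is constant on each $A_i\times B_j$; let $\nph_0(i,j)$ be
its value, or $0$ if the rectangle is empty. Since $a(x)\in A$ and $b(y)\in B$ almost
everywhere, the claim follows.

(ii) Suppose that $\|\nph\|_\Sch\le\gamma$ for Haar measure. A finite submatrix
$(\nph(s_i,t_j))$ does not change when the points $s_i$ and $t_j$ are moved slightly. By
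Fubini's theorem, they can be moved so that the factorisation of Theorem \ref{th_gro}
holds at every $(s_i,t_j)$. Thus $\|\nph\|_\Sch\le\gamma$ for counting measure.

Conversely, suppose that $\nph(s,t)=\ip{a(s)}{b(t)}$ everywhere, with $\|a(s)\|\le\gamma$
and $\|b(t)\|\le1$. Let $D\subseteq G$ be countable and dense. Distinct rows of $\nph$
differ at a point of $D$, so the projections of the corresponding vectors $a(s)$ onto the
closed span of $b(D)$ are at distance at least $1$. This span is separable, so there are
only countably many distinct rows, and each occurs for a closed set of $s$. The same
holds for columns. Replacing $a$ and $b$ by their values at one representative of each of
these closed sets gives Borel maps with countable range. The rest follows from Theorem
\ref{th_gro}.
\end{proof}

\section{Integer-valued functions and kernels}\label{s_int}

\subsection{A Poincar\'e inequality}

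In this subsection, $E$ is a finite-dimensional real Hilbert space, $\lambda>0$, and
$\cl F\subseteq E$ is a finite non-empty set with $\|f\|^2\le R$ for all $f\in\cl F$.
Given a probability measure $\omega$ on $\cl F$, we write $H(\omega)$ for its entropy and
$f$ for a random element with distribution $\omega$. We set
\[
\zeta=f+\lambda^{-1/2}\xi,
\]
where $\xi$ is a standard Gaussian vector in $E$, independent of $f$.

The following lemma is in the spirit of the entropy-efficient decompositions of measures
in \cite{Aus,Eld}. The link between the second variation of entropy and maximal
correlation, used in its proof, can be found in \cite{AGKN}.

\begin{lemma}\label{l_poin}
There is a probability measure $\omega$ on $\cl F$ such that
$H(\omega)\ge\log|\cl F|-\lambda R$ and, for every real polynomial $\Theta$ on $E$,
\begin{equation}\label{eq_poin}
\Var\Theta(\zeta)\le\frac2\lambda\,\EE\|\nabla\Theta(\zeta)\|^2.
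\end{equation}
\end{lemma}

\begin{proof}
For $v\in E$, let $p_v$ be the density of $v+\lambda^{-1/2}\xi$, and let
$p_\omega=\sum_f\omega(f)p_f$. The mutual information of $f$ and $\zeta$ is
\[
I(\omega)=\int p_0\log p_0-\int p_\omega\log p_\omega,
\]
a continuous function of $\omega$. Writing $D$ for relative entropy, we have
\[
0\le I(\omega)=\sum_f\omega(f)D(p_f\|p_0)-D(p_\omega\|p_0)\le\lambda R/2.
\]
Choose $\omega$ so as to maximise $H(\omega)-2I(\omega)$. Comparison with the uniform
measure gives the bound on $H(\omega)$.

Let $\phi:\cl F\to\RR$ satisfy $\EE\phi(f)=0$, and let
$\bar\phi(\zeta)=\EE[\phi(f)\mid\zeta]$, which is bounded. For small $|t|$, the measure
$\omega_t=(1+t\phi)\omega$ is a probability measure and
$p_{\omega_t}=(1+t\bar\phi)p_\omega$. The second derivatives at $t=0$ of $H(\omega_t)$
and $I(\omega_t)$ are $-\EE\phi(f)^2$ and $-\EE\bar\phi(\zeta)^2$, respectively. By
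maximality,
\begin{equation}\label{eq_cor}
\EE\bar\phi(\zeta)^2\le\tfrac12\EE\phi(f)^2.
\end{equation}

To prove \eqref{eq_poin}, we may assume that $\EE\Theta(\zeta)=0$. Put
$\phi(f)=\EE[\Theta(\zeta)\mid f]$. Then
$\EE\phi(f)^2=\EE[\phi(f)\Theta(\zeta)]=\EE[\bar\phi(\zeta)\Theta(\zeta)]$, so
\eqref{eq_cor} and the Cauchy--Schwarz inequality give
$\EE\phi(f)^2\le\frac12\EE\Theta(\zeta)^2$. On the other hand, the Gaussian Poincar\'e
inequality, applied conditionally on $f$, gives
\[
\EE\Theta(\zeta)^2-\EE\phi(f)^2\le\lambda^{-1}\EE\|\nabla\Theta(\zeta)\|^2.
\]
Together these two inequalities imply \eqref{eq_poin}.
\end{proof}

Put $m=\EE f$ and $w=f-m$. Define symmetric tensors $T_j\in E^{\otimes j}$ by the Taylor
expansion at the origin
\begin{equation}\label{eq_cum}
\log\EE e^{\ip{w}{z}}=\sum_{j\ge2}\ip{T_j}{z^{\otimes j}}.
\end{equation}
We estimate their Hilbert--Schmidt norms by means of Appell polynomials \cite{Ans}. These
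polynomials are also used to relate cumulants to Poincar\'e constants in recent work on
log-concave measures; see \cite{BK,LZ}.

\begin{lemma}\label{l_cum}
Suppose that \eqref{eq_poin} holds, and let $\rho=\sqrt{\lambda/2}$. Then
$\|T_j\|\le j^{-1}\rho^{1-j}\sqrt R$ for all $j\ge2$.
\end{lemma}

\begin{proof}
Define polynomials $P_j$ on $E$, with values in the symmetric tensors of order $j$, by the
expansion at $z=0$
\begin{equation}\label{eq_app}
\frac{e^{\ip{x}{z}}}{\EE e^{\ip{\zeta}{z}}}=\sum_{j\ge0}\ip{P_j(x)}{z^{\otimes j}}.
\end{equation}
Then $P_0=1$. Since $\zeta$ has all exponential moments, we may take expectations of the
Taylor coefficients at $x=\zeta$, and we find that $\EE P_j(\zeta)=0$ for $j\ge1$.

Let $(e_a)$ be an orthonormal basis of $E$. Write a symmetric tensor $T$ of order
$j\ge1$ as $\sum_ae_a\otimes T^a$. The tensors $T^a$ are symmetric and
$\sum_a\|T^a\|^2=\|T\|^2$. Differentiating \eqref{eq_app} in $x$ gives
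$\partial_a\ip{T}{P_j(x)}=\ip{T^a}{P_{j-1}(x)}$. By \eqref{eq_poin},
\[
\EE\ip{T}{P_j(\zeta)}^2\le\rho^{-2}\sum_a\EE\ip{T^a}{P_{j-1}(\zeta)}^2,
\]
and hence, by induction,
\begin{equation}\label{eq_appb}
\EE\ip{T}{P_j(\zeta)}^2\le\rho^{-2j}\|T\|^2,\qquad j\ge0.
\end{equation}

Let $w_a=\ip{w}{e_a}$. As $\xi$ is independent of $f$,
\[
\frac{\EE[w_ae^{\ip{\zeta}{z}}]}{\EE e^{\ip{\zeta}{z}}}
=\frac{\EE[w_ae^{\ip{w}{z}}]}{\EE e^{\ip{w}{z}}}
=\frac{\partial}{\partial z_a}\log\EE e^{\ip{w}{z}}.
\]
Comparing coefficients, we obtain $jT_j^a=\EE[w_aP_{j-1}(\zeta)]$. Take the inner product
with $T_j^a$ and apply the Cauchy--Schwarz inequality and \eqref{eq_appb}. This gives
$j\|T_j^a\|\le\rho^{1-j}(\EE w_a^2)^{1/2}$. Now square, sum over $a$, and use
$\EE\|w\|^2\le R$.
\end{proof}

\subsection{Averages of integer-valued functions}

\begin{proposition}\label{p_mean}
Let $K$ be a multiplicative kernel on $Y$, and let $\cl F\subseteq\HH_K$ be a finite
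non-empty set of integer-valued functions with $\|f\|_K^2\le R$. Let $J\ge1$ be an integer
and $\lambda=648J^2$. Then there exist a probability measure $\omega$ on $\cl F$, with
mean $m$, and an integer-valued function $g\in\HH_K$ such that
\[
H(\omega)\ge\log|\cl F|-\lambda R\quad\text{and}\quad
\|g-m\|_K\le2\cdot4^{-J}\sqrt R.
\]
\end{proposition}

\begin{proof}
Apply Lemmas \ref{l_poin} and \ref{l_cum} in the span $E$ of $\cl F$; here $\rho=18J$. Let
$Q_j(y)=\ip{T_j}{k_y^{\otimes j}}$. Then $|Q_j(y)|\le\rho^{1-j}\sqrt R$ and, by Lemma
\ref{l_mult},
\begin{equation}\label{eq_Q}
\|Q_j\|_K\le j^{-1}(\sqrt2/\rho)^{j-1}\sqrt R.
\end{equation}

Fix $y\in Y$. The series $\ell(t)=\sum_{j\ge2}Q_j(y)t^j$ converges in the complex disc
$|t|<\rho$. In \eqref{eq_cum}, take $z$ to be a small multiple of the projection of $k_y$
onto $E$. By the identity theorem,
\[
e^{\ell(t)+tm(y)}=\EE e^{tf(y)},\qquad|t|<\rho.
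\]
The right hand side has period $2\pi i$, because $f(y)$ is an integer. Therefore the
continuous function
\[
t\mapsto m(y)+\frac{\ell(t+2\pi i)-\ell(t)}{2\pi i}
\]
is integer-valued on the convex set $\{t:|t|<\rho,\ |t+2\pi i|<\rho\}$. It is thus
constant there, and we define $g(y)\in\ZZ$ to be its value. Since $\ell(0)=0$ and
$2\pi J<\rho$, we have $\ell(2\pi in)=2\pi in\,(g(y)-m(y))$ for all integers $n$ with
$|n|\le J$. In other words,
\begin{equation}\label{eq_per}
\sum_{j\ge2}(2\pi in)^{j-1}Q_j(y)=
\begin{cases}g(y)-m(y)&\text{if }0<|n|\le J,\\0&\text{if }n=0.\end{cases}
\end{equation}

We combine these identities so as to cancel the terms of low order. Let
\[
b_n=(-1)^{n+1}\binom{2J}{J+n}\Big/\binom{2J}{J},\qquad|n|\le J.
\]
These are proportional to the coefficients of a finite difference of order $2J$, so
$\sum_nb_nP(n)=0$ for every polynomial $P$ of degree less than $2J$. As $b_0=-1$, it
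follows that $\sum_{n\ne0}b_n=1$. Multiplying \eqref{eq_per} by $b_n$ and summing, we
obtain
\[
g(y)-m(y)=\sum_{j>2J}c_jQ_j(y),\qquad\text{where}\quad c_j=\sum_nb_n(2\pi in)^{j-1}.
\]
The numbers $c_j$ do not depend on $y$, and they are real because $b_{-n}=b_n$. Since
$|b_n|\le1$, we have $|c_j|\le j(2\pi J)^{j-1}$ for $j>2J$. By \eqref{eq_Q} and the
inequality $2\sqrt2\pi/18<1/2$,
\[
\sum_{j>2J}|c_j|\,\|Q_j\|_K\le\sqrt R\sum_{j>2J}2^{1-j}=2\cdot4^{-J}\sqrt R.
\]
Thus the series for $g-m$ converges in $\HH_K$, and the proof is complete.
\end{proof}

\subsection{Irreducible functions}

For $\gamma\ge1$, we set
\begin{equation}\label{eq_par}
\begin{gathered}
R=2\gamma^2,\qquad J=\lceil\log_4(64R)\rceil,\qquad\lambda=648J^2,\\
M(\gamma)=\lceil32R^{3/2}e^{4\lambda R}\rceil,\qquad L(\gamma)=2M(\gamma)^2.
\end{gathered}
\end{equation}
Note that $L(\gamma)$ satisfies \eqref{eq_L}.

\begin{theorem}\label{th_main}
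Let $K_0$ be a normalised kernel on $Y$, let $K=1-\sqrt{1-K_0}$, and let $\gamma\ge1$.
There is a set $\cl I\subseteq\HH_K$ of integer-valued functions with the following
properties:
\begin{enumerate}[i.]
\item every integer-valued $f\in\HH_{K_0}$ with $\|f\|_{K_0}\le\gamma$ is a sum of at most
$M(\gamma)$ elements of $\cl I$, repetitions being allowed;
\item $\sum_{h\in\cl I}|h(y)|\le M(\gamma)$ for every $y\in Y$;
\item $\cl I$ is invariant under every permutation of $Y$ that preserves $K_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
All norms in this proof are taken in $\HH_K$. Call a non-zero integer-valued $f\in\HH_K$
\emph{irreducible} if it is not the sum of two integer-valued elements of $\HH_K$, each
of squared norm at most $\|f\|^2-1/16$. Let $\cl I$ be the set of irreducible functions
with $\|f\|^2\le R$. A permutation that preserves $K_0$ also preserves $K$, and so acts
isometrically on $\HH_K$. This proves (iii).

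By induction on $\lceil16\|f\|^2\rceil$, every integer-valued $f$ with $\|f\|^2\le R$ is a
sum of at most $2^{16\|f\|^2}$ elements of $\cl I$. If $\|f\|_{K_0}\le\gamma$, then
$\|f\|^2\le R$ by Lemma \ref{l_mult} and (K1). As $2^{16R}\le M(\gamma)$, this proves (i).

For (ii), fix $y\in Y$ and $r\le R$, and let $N=\lceil e^{4\lambda R}\rceil$. We claim that
there are fewer than $N$ irreducible functions $f$ with
\[
r-\tfrac1{16}<\|f\|^2\le r\quad\text{and}\quad f(y)\ge1.
\]
Suppose that $\cl F$ is a set of exactly $N$ such functions, and take $\omega$, $m$ and $g$
from Proposition \ref{p_mean}. Then $H(\omega)\ge\frac34\log N$. If $\omega$ had an atom of
mass at least $1/2$, we would have $H(\omega)\le\log2+\frac12\log N$, which is smaller.
Hence two independent samples $f,f'$ from $\omega$ differ with probability at least $1/2$,
and
\[
\EE\|f-m\|^2=\tfrac12\EE\|f-f'\|^2\ge\tfrac14.
\]
Moreover, $\|m\|\ge m(y)\ge1$ and $\|m\|^2+\EE\|f-m\|^2=\EE\|f\|^2\le r$. It follows that
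$\|m\|^2\le r-1/4$, and that $\|f_0-m\|^2\le r-1$ for some $f_0\in\cl F$. Replacing $m$ by
$g$ increases each of these two squared norms by at most
\[
2\sqrt R\,\|g-m\|+\|g-m\|^2\le8\cdot4^{-J}R\le\tfrac18.
\]
Thus $\|g\|^2$ and $\|f_0-g\|^2$ are at most $r-1/8<\|f_0\|^2-1/16$. This contradicts the
irreducibility of $f_0$ and proves the claim.

The interval $[1,R]$ is covered by at most $16R$ intervals $(r-\frac1{16},r]$ with
$r\le R$, and $\cl I=-\cl I$. Therefore at most $32Re^{4\lambda R}$ functions $h\in\cl I$
are non-zero at $y$. Each of them satisfies $|h(y)|\le\sqrt R$, and (ii) follows.
\end{proof}

\section{Idempotent multipliers}\label{s_idem}

Throughout this section $\gamma\ge1$, and $L(\gamma)$ is given by \eqref{eq_par}. We state
the results for integer-valued multipliers, of which idempotents are a special case.

\subsection{Central Schur multipliers}

We begin with an invariant statement for matrices.

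\begin{proposition}\label{p_inv}
Let a group $\Gamma$ act freely on the sets $X$ and $Y$, and let $\nph:X\times Y\to\ZZ$ be
invariant under the diagonal action. Suppose that $K_0$ is a $\Gamma$-invariant normalised
kernel on $Y$ such that $\|\nph(x,\cdot)\|_{K_0}\le\gamma$ for all $x$. Then $\nph$ is a
signed sum of $L(\gamma)$ blocky $\Gamma$-invariant sets, with half of the signs positive.
\end{proposition}

\begin{proof}
Let $M=M(\gamma)$, and let $\cl I$ be given by Theorem \ref{th_main}. The group acts on
$\cl I$ by $(\sigma h)(y)=h(\sigma^{-1}y)$. For each $x$, choose a list
$h_1^x,h_2^x,\dots$ of at most $M$ elements of $\cl I$ with sum $\nph(x,\cdot)$. For each
$y$, choose a list $g_1^y,g_2^y,\dots$ in which every $h\in\cl I$ occurs exactly $|h(y)|$
times; it has length at most $M$. Since the actions are free, we can make these choices at
one point of each orbit and extend them by $h_i^{\sigma x}=\sigma h_i^x$ and
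$g_j^{\sigma y}=\sigma g_j^y$.

For $1\le i,j\le M$ and $\epsilon\in\{-1,1\}$, let $E_{i,j}^\epsilon$ be the set of pairs
$(x,y)$ for which $h_i^x$ and $g_j^y$ are defined and equal, and $g_j^y(y)$ has sign
$\epsilon$. This set is invariant. It is also blocky, with one rectangle for each common
value of $h_i^x$ and $g_j^y$. Finally,
\[
\sum_{i,j,\epsilon}\epsilon\,\chi_{E_{i,j}^\epsilon}(x,y)=\sum_ih_i^x(y)=\nph(x,y).
\qedhere
\]
\end{proof}

\begin{theorem}\label{th_schur}
Let $X$ and $Y$ be standard measure spaces, or sets with counting measure. Every
integer-valued Schur multiplier on $X\times Y$ of norm at most $\gamma$ is, almost
everywhere, a signed sum of $L(\gamma)$ blocky sets.
\end{theorem}

\begin{proof}
For counting measures, take $a$ and $b$ from Theorem \ref{th_gro} and set
$K_0(y,y')=\ip{b(y)}{b(y')}$. By (K2), Proposition \ref{p_inv} applies with the trivial
group. For standard measure spaces, decompose the matrix $\nph_0$ of Lemma \ref{l_red}(i)
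and take preimages of the resulting blocky sets.
\end{proof}

Theorems \ref{th_cent}(i) and \ref{th_schur}, together with the triangle inequality, give
the following extension of \cite[Proposition 5.1]{MPTT}.

\begin{corollary}\label{c_cent}
Let $\nph:X\times Y\times Z\to\ZZ$ be a bounded measurable function, continuous in the
$Z$-variable. The following are equivalent:
\begin{enumerate}[i.]
\item $\nph$ is a central Schur $C_0(Z)$-multiplier;
\item there exists $n$ such that every $\nph_z$ is, almost everywhere, a signed sum of $n$
blocky sets.
\end{enumerate}
Moreover, (ii) implies $\|\nph\|_\Sch\le n$, and if $\|\nph\|_\Sch\le\gamma$ then one can
take $n=L(\gamma)$.
\end{corollary}

\subsection{Central Herz--Schur multipliers}

We view $\cl G=Z\times G$ as a groupoid, with $(z,t)(zt,s)=(z,ts)$ and
$(z,t)^{-1}=(zt,t^{-1})$. The element $(z,t)$ has range $z$ and domain $zt$. A set
$W\subseteq\cl G$ will be called a \emph{coset} if $ab^{-1}c\in W$ whenever $a,b,c\in W$
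and the product is defined. Thus \cite[Theorem 5.3]{MPTT} states that, for a closed and
open set $V$, the map $F_{\chi_V}$ is a contractive Herz--Schur multiplier if and only if
$V$ is a coset. We write $G_z=\{h\in G:zh=z\}$ for the stabiliser of $z$.

\begin{theorem}\label{th_hs}
Let $\psi:Z\times G\to\ZZ$ be bounded and continuous. Consider the conditions:
\begin{enumerate}[i.]
\item $F_\psi$ is a Herz--Schur $(C_0(Z),G,\alpha)$-multiplier;
\item there exists $n$ such that every $\psi_z$ is, almost everywhere, a signed sum of $n$
blocky subsets of $G\times G$;
\item there exists $n$ such that $\psi$ is a signed sum of $n$ cosets of $\cl G$.
\end{enumerate}
Conditions (i) and (ii) are equivalent, and are implied by (iii). If every stabiliser
$G_z$ is amenable, then all three are equivalent. Moreover, each of (ii) and (iii) implies
$\|F_\psi\|_\HS\le n$. If $\|F_\psi\|_\HS\le\gamma$, then one can take $n=L(\gamma)$ in
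(ii), and also in (iii) when the stabilisers are amenable.
\end{theorem}

\begin{proof}
(i)$\iff$(ii) follows, with the stated bounds, from Theorems \ref{th_cent}(ii) and
\ref{th_schur}.

For $z\in Z$, define $q_z(s,t)=(zt^{-1},ts^{-1})$, so that $\psi_z=\psi\circ q_z$. The map
$q_z$ sends $G\times G$ onto $zG\times G$, and its fibres are the orbits of the action
$(s,t)\mapsto(sh,th)$ of $G_z$. We have
\[
q_z(s_2,t_1)\,q_z(s_2,t_2)^{-1}\,q_z(s_1,t_2)=q_z(s_1,t_1).
\]
Every defined product $ab^{-1}c$ in $zG\times G$ has this form. Indeed, if
$b=q_z(s_2,t_2)$, then the elements with the same domain as $b$ are the $q_z(s_2,t_1)$,
and those with the same range are the $q_z(s_1,t_2)$. Consequently, as in the proof of
\cite[Theorem 5.3]{MPTT}, a set $W\subseteq zG\times G$ is a coset if and only if
$q_z^{-1}(W)$ has the 3-of-4 property. Also, a subset of $\cl G$ is a coset if and only if
its intersection with each set $zG\times G$ is one.

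(iii)$\implies$(i) Each $\psi_z$ is a signed sum of $n$ sets with the 3-of-4 property, so
it has norm at most $n$ for counting measure. By Lemma \ref{l_red}(ii) and Theorem
\ref{th_cent}(ii), $\|F_\psi\|_\HS\le n$.

(i)$\implies$(iii) Suppose that $\|F_\psi\|_\HS\le\gamma$ and that the stabilisers are
amenable. Fix $z$. By Theorem \ref{th_cent}(ii), Lemma \ref{l_red}(ii), (K1) and (K2),
there is a normalised Borel kernel $K_1$ on $G$ such that
$\psi_z(s,\cdot)\otimes\psi_z(s,\cdot)\preceq\gamma^2K_1$ for all $s$. As
$\psi_z(sh,th)=\psi_z(s,t)$ for $h\in G_z$, the same inequality holds for each of the
kernels $(t,t')\mapsto K_1(th,t'h)$. Let $K_0(t,t')$ be the value of a fixed left
invariant mean on $L^\infty(G_z)$ at the function $h\mapsto K_1(th,t'h)$. Then $K_0$ is a
normalised kernel, invariant under right translation by $G_z$, and
$\|\psi_z(s,\cdot)\|_{K_0}\le\gamma$ for all $s$ by (K1).

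By Proposition \ref{p_inv}, $\psi_z$ is a signed sum of $L(\gamma)$ sets that are
$G_z$-invariant and have the 3-of-4 property. Their images under $q_z$ are cosets, and they
decompose the restriction of $\psi$ to $zG\times G$. Carry this out for one point $z$ in
each orbit. The same sequence of signs can be used for all orbits, and taking unions over
the orbits gives (iii).
\end{proof}

\begin{remark}
The cosets in (iii) are chosen orbit by orbit, and we do not claim that they are open or
Borel. Amenability cannot be omitted. Let $Z$ be a point and $V$ be the set of generators
of a free group $G$ of infinite rank. By a classical example going back to Leinert
\cite{Lei}, $\chi_V$ is a Herz--Schur multiplier that does not belong to $B(G)$, whereas
every signed sum of cosets belongs to $B(G)$.
\end{remark}

\subsection{Groups and convolution multipliers}

\begin{theorem}\label{th_host}
Let $G$ be a locally compact group. Every integer-valued $u\in B(G)$ with
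$\|u\|_{B(G)}\le\gamma$ is a signed sum of $L(\gamma)$ cosets of open subgroups of $G$.
\end{theorem}

\begin{proof}
Write $u(s)=\ip{\pi(s)\xi}{\eta}$, where $\pi$ is a continuous unitary representation,
$\|\xi\|\le1$ and $\|\eta\|\le\gamma$. The kernel
$K_0(s,t)=\operatorname{Re}\ip{\pi(s)\xi}{\pi(t)\xi}$ is normalised, continuous and left
invariant, and $\|u\|_{K_0}\le\gamma$ by (K2). Let $K$ and $\cl I$ be as in Theorem
\ref{th_main}. Since $u$ is a sum of at most $M(\gamma)$ elements of $\cl I$, it suffices to
show that each $h\in\cl I$ is a signed sum of $M(\gamma)$ open cosets.

Let $S=\{s\in G:h(s\,\cdot)=h\}$. The kernel $K$ is continuous and left invariant, so left
translation is a strongly continuous action of $G$ on $\HH_K$ by isometries. Distinct
translates of $h$ are at distance at least $1$, and hence the subgroup $S$ is open. The
function $h$ is constant on each coset $Sx$. Distinct cosets $Sx$ give distinct functions
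$h(x\,\cdot)$, all of which belong to $\cl I$. Theorem \ref{th_main}(ii), applied at the
identity, shows that $\sum_{Sx}|h(x)|\le M(\gamma)$. As $h=\sum_{Sx}h(x)\chi_{Sx}$, the
proof is complete.
\end{proof}

If $G$ is abelian, with dual group $\widehat G$, then the algebra
$\Sch^{\mathrm{id}}_{\mathrm{conv}}(G)$ of convolution multipliers coincides isometrically
with $B(G\times\widehat G)$ \cite[Theorem 4.1]{MPTT}. We thus obtain the following
complement to \cite[Corollary 5.10]{MPTT}.

\begin{corollary}
Let $G$ be abelian. Every idempotent in $\Sch^{\mathrm{id}}_{\mathrm{conv}}(G)$ of norm at
most $\gamma$ is a signed sum of $L(\gamma)$ open cosets of $G\times\widehat G$.
\end{corollary}

\section{Groups of prime order}\label{s_prime}

Let $p$ be a prime and let $u:\ZZ_p\to\ZZ$ be non-constant. Its norm in $B(\ZZ_p)$, which
is also its Herz--Schur norm, is
\[
\|u\|=\sum_{j\in\ZZ_p}|\hat u(j)|,\qquad\text{where}\quad
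\hat u(j)=\frac1p\sum_{x\in\ZZ_p}u(x)e^{-2\pi ijx/p}.
\]
Let $N(u)$ be the least number of points at which $u$ differs from a constant.

\begin{theorem}\label{th_prime}
We have $N(u)\le21\exp(2000\|u\|)$.
\end{theorem}

Let $A(x,y)=u(x-y)$; the singular values of $A$ are the numbers $p|\hat u(j)|$. For finite
sequences $S$ and $T$ in $\ZZ_p$, we write $A_{S,T}$ for the matrix with rows indexed by
$S$ and columns indexed by $T$. A \emph{sample} is a finite sequence of independent
uniformly distributed elements of $\ZZ_p$; different samples are taken to be independent.
For samples $S$ and $T$ of lengths $a$ and $b$, let
\[
r(a,b)=\EE\rank A_{S,T}.
\]
This is non-decreasing in each variable, and $r(a,0)=r(0,b)=0$. We bound $r(k,k)$ from
above in terms of $\|u\|$, and from below in terms of $N(u)$. The computation of an
expected determinant in the first lemma is familiar from volume sampling \cite{DRVW}.

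\begin{lemma}\label{l_det}
We have $\displaystyle\sum_{k\ge1}\frac{r(k,k)}{k^2}\le\frac{\pi}{\log2}\,\|u\|$.
\end{lemma}

\begin{proof}
For a real matrix $B$, let $e_l(B)$ be the sum of the squares of its $l\times l$ minors,
with $e_0(B)=1$. By the Cauchy--Binet formula, $e_l(B)$ is the $l$th elementary symmetric
function of the squares of the singular values of $B$. Suppose that $B$ has integer entries
and non-zero singular values $\sigma_1,\dots,\sigma_d$. Then
$\prod_i\sigma_i^2=e_d(B)$ is a positive integer, so
\[
\sum_le_l(B)=\prod_{i=1}^d(1+\sigma_i^2)\ge\prod_{i=1}^d2\sigma_i\ge2^{\rank B}.
\]
If $S$ and $T$ are samples of length $k$, then
\[
\EE\,e_l(A_{S,T})=\binom kl^2\frac{(l!)^2}{p^{2l}}\,e_l(A)\le(k/p)^{2l}e_l(A).
\]
Summing over $l$ and using Jensen's inequality, we obtain
\[
2^{r(k,k)}\le\EE\,2^{\rank A_{S,T}}\le\prod_{j\in\ZZ_p}\big(1+k^2|\hat u(j)|^2\big).
\]
For $c\ge0$, the function $s^{-2}\log(1+c^2s^2)$ is non-increasing on $(0,\infty)$, and so
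\[
\sum_{k\ge1}\frac{\log(1+c^2k^2)}{k^2}\le\int_0^\infty\frac{\log(1+c^2s^2)}{s^2}\,ds=\pi c.
\]
The lemma follows on taking $c=|\hat u(j)|$ and summing over $j$.
\end{proof}

\begin{lemma}\label{l_rank}
If $\max\{20,\,p/N(u)\}\le k\le p$, then $r(k,k)>k/400$.
\end{lemma}

\begin{proof}
Put $\eta=1/400$ and suppose that $r(k,k)\le\eta k$. Let $\cl A$ be the set of integers in
$[k/4,k/2]$; then $|\cl A|\ge k/5$.

\smallskip\noindent\emph{Step 1: predicting an entry.}
Call $x$ a \emph{dependent row} for $(S,T)$ if $A_{x,T}=cA_{S,T}$ for some rational row
vector $c$. Call $y$ a \emph{dependent column} if $A_{S,y}=A_{S,T}\,d$ for some rational
column vector $d$. When both conditions hold, set
\[
P_{S,T}(x,y)=cA_{S,T}\,d=cA_{S,y}=A_{x,T}\,d.
\]
The last two expressions show that this does not depend on the choice of $c$ and $d$. The
matrix $P_{S,T}$, indexed by the dependent rows and columns, has rank at most
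$\rank A_{S,T}$.

Let $S$ and $T$ be samples of lengths $a$ and $b$. By translation invariance, the
probability that $x$ is not a dependent row is the same for all $x$. It therefore equals
$r(a+1,b)-r(a,b)$. This probability is non-increasing in $a$, so it is at most $r(a,b)/a$.
In particular, it is at most $4\eta$ if $a\in\cl A$ and $b\le k$. The same holds for
columns, with the roles of $a$ and $b$ exchanged.

\smallskip\noindent\emph{Step 2: the predictions agree.}
Let $S,T,S',T'$ be samples with lengths in $\cl A$, and write $SS'$ and $TT'$ for the
concatenations. Call a row \emph{good} if it is dependent for both $(S,TT')$ and
$(S',TT')$. Call a column \emph{good} if it is dependent for both $(SS',T)$ and $(SS',T')$.
By Step 1, each fixed row or column is good with probability at least $1-8\eta$.

Suppose that the row $x$ and the column $y$ are good. Then $P_{S,T}(x,y)$ and
$P_{S',T'}(x,y)$ are defined. Choosing $c$ and $d'$ with $A_{x,TT'}=cA_{S,TT'}$ and
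$A_{SS',y}=A_{SS',T'}\,d'$, we find that
\begin{equation}\label{eq_agree}
P_{S,T}(x,y)=cA_{S,y}=cA_{S,T'}\,d'=A_{x,T'}\,d'=P_{S',T'}(x,y).
\end{equation}

Fix $n\in\cl A$, and let all four samples have length $n$. By \eqref{eq_agree}, two
independent copies of $P_{S',T'}(x,y)$ are defined and equal with probability at least
$1-16\eta$. Hence there is a unique rational number $P(x,y)$ that $P_{S',T'}(x,y)$ takes
with probability at least $1-16\eta$. By uniqueness and translation invariance,
$P(x,y)=v(x-y)$ for a rational-valued function $v$. Applying \eqref{eq_agree} again, we see
that for samples $S$ and $T$ of any lengths in $\cl A$, and for all $x$ and $y$,
\begin{equation}\label{eq_maj}
\PP\big(P_{S,T}(x,y)\text{ is defined and equals }P(x,y)\big)\ge1-32\eta>\tfrac12.
\end{equation}

\smallskip\noindent\emph{Step 3: the function $v$ is constant.}
Let all four samples have length $n$. Given $(S,T)$, let $X_0$ and $Y_0$ be the sets of rows
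and columns that are good with conditional probability at least $9/10$. By Markov's
inequality, the complement of each has expected size at most $80\eta p$.

Fix $(S,T)$ and $(x,y)\in X_0\times Y_0$. Over the choice of $(S',T')$, the identity
\eqref{eq_agree} holds with probability at least $4/5$, while $P_{S',T'}(x,y)=P(x,y)$ with
probability greater than $1/2$. Thus $P_{S,T}(x,y)=P(x,y)$. It follows that
\[
\rank P\le\rank A_{S,T}+(p-|X_0|)+(p-|Y_0|).
\]
Taking expectations gives $\rank P\le\eta k+160\eta p<p-1$, so $\hat v(j)=0$ for some
$j\ne0$. The rational polynomial $\sum_{x=0}^{p-1}v(x)t^x$ thus vanishes at a primitive
$p$th root of unity, and is therefore a multiple of $1+t+\dots+t^{p-1}$. Hence $v$ is
constant.

\smallskip\noindent\emph{Step 4: the function $u$ is close to $v$.}
Border the matrix $A_{S,T}$ with a row $x$ and a column $y$. If at least one of them is not
dependent, then the increase in rank is the sum of the increases caused by each of them
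separately. If both are dependent, then the rank increases by $1$ when
$A(x,y)\ne P_{S,T}(x,y)$, and is unchanged otherwise. Consequently,
\[
\delta(a,b):=r(a+1,b+1)-r(a+1,b)-r(a,b+1)+r(a,b)
\]
is the probability that $P_{S,T}(x,y)$ is defined and differs from $A(x,y)$, where $S$ and
$T$ are samples of lengths $a$ and $b$, and $x$ and $y$ are independent and uniform. In
particular, $\delta(a,b)\ge0$. Since $v$ is constant, $A(x,y)\ne P(x,y)$ with probability at
least $N(u)/p$. By \eqref{eq_maj}, $\delta(a,b)\ge N(u)/(2p)$ for $a,b\in\cl A$. Hence
\[
\frac{k^2}{25}\cdot\frac{N(u)}{2p}\le\sum_{0\le a,b<k}\delta(a,b)=r(k,k)\le\eta k.
\]
This gives $kN(u)\le p/8$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_prime}]
Write $N=N(u)$. We may assume that $N>21$. As $N\le p$, the integer
$k_0=\lceil20p/N\rceil$ satisfies $\max\{20,p/N\}\le k_0\le21p/N<p$. By Lemmas \ref{l_det}
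and \ref{l_rank},
\[
\frac{\pi}{\log2}\,\|u\|\ge\frac1{400}\sum_{k=k_0}^p\frac1k\ge\frac1{400}\log\frac N{21}.
\]
It remains to note that $400\pi/\log2<2000$.
\end{proof}

Since $\|u\|\ge\|u\|_\infty\ge1$, Theorem \ref{th_prime} implies \eqref{eq_litt}. Fixing a
finite set of integers and letting $p\to\infty$, we also recover the theorem of
\cite{Kon,MPS}.

\begin{corollary}\label{c_opt}
There is an absolute constant $C$ such that, for every prime $p$ and every $\gamma\ge1$,
each function $u:\ZZ_p\to\ZZ$ with $\|u\|\le\gamma$ is a signed sum of at most
$e^{C\gamma}$ cosets. This is optimal up to the value of $C$, even for idempotents.
\end{corollary}

\begin{proof}
The cosets in $\ZZ_p$ are the points and the whole group. A constant $u$ needs at most
$\gamma$ of them. Otherwise, let $c$ be a most frequent value of $u$. As
$\|u\|_\infty\le\gamma$, the identity $u=c+\sum_x(u(x)-c)\chi_{\{x\}}$ uses at most
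$\gamma+2\gamma N(u)$ cosets, and Theorem \ref{th_prime} gives the bound.

For optimality, let $p$ be odd and let $u$ be the characteristic function of
$\{1,\dots,(p-1)/2\}$. Then $|\hat u(j)|\le1/(2|j|)$ for $0<|j|<p/2$, so
$\|u\|\le2+\log p$. Any representation of $u$ as a signed sum of cosets uses at least
$N(u)=(p-1)/2$ points.
\end{proof}

\begin{remark}
By Theorem \ref{th_host} and Corollary \ref{c_opt}, the logarithm of the number of cosets
needed in the Cohen--Host theorem lies, in the worst case, between constant multiples of
$\gamma$ and $\gamma^2\log^2(2\gamma)$. We have not determined whether the lower estimate is
the truth for all groups. For Theorem \ref{th_schur}, where no invariance is required, we do
not know of a superpolynomial lower bound.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AGKN} V. Anantharam, A. Gohari, S. Kamath and C. Nair, \emph{On maximal
correlation, hypercontractivity, and the data processing inequality studied by Erkip and
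Cover}, arXiv:1304.6133.

\bibitem{Ans} M. Anshelevich, \emph{Appell polynomials and their relatives}, Int. Math.
Res. Not. (2004), no. 65, 3469--3531.

\bibitem{Aro} N. Aronszajn, \emph{Theory of reproducing kernels}, Trans. Amer. Math. Soc.
\textbf{68} (1950), 337--404.

\bibitem{Aus} T. Austin, \emph{Multi-variate correlation and mixtures of product measures},
Kybernetika \textbf{56} (2020), 459--499.

\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan, \emph{A dimension-free bound on the
Poincar\'e constant of isotropic log-concave measures}, arXiv:2610.07728.

\bibitem{BGHJN} C. Beke, M. K. Goh, H. Hatami, S. Jaffe and D. Naylor, \emph{A
characterization of idempotent Schur multipliers}, arXiv:2607.14316.

\bibitem{Car} G. Carenini, \emph{Blocky matrices and group idempotents}, Electronic
Colloquium on Computational Complexity, Report TR26-153 (2026).

\bibitem{Coh} P. J. Cohen, \emph{On a conjecture of Littlewood and idempotent measures},
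Amer. J. Math. \textbf{82} (1960), 191--212.

\bibitem{DRVW} A. Deshpande, L. Rademacher, S. Vempala and G. Wang, \emph{Matrix
approximation and projective clustering via volume sampling}, Theory Comput. \textbf{2}
(2006), 225--247.

\bibitem{Eld} R. Eldan, \emph{Taming correlations through entropy-efficient measure
decompositions with applications to mean-field approximation}, Probab. Theory Related
Fields \textbf{176} (2020), 737--755.

\bibitem{GH} M. K. Goh and H. Hatami, \emph{Block complexity and idempotent Schur
multipliers}, Int. Math. Res. Not. (2025).

\bibitem{GK} B. Green and S. Konyagin, \emph{On the Littlewood problem modulo a prime},
Canad. J. Math. \textbf{61} (2009), 141--164.

\bibitem{GS} B. Green and T. Sanders, \emph{A quantitative version of the idempotent theorem
in harmonic analysis}, Ann. of Math. (2) \textbf{168} (2008), 1025--1054.

\bibitem{Hos} B. Host, \emph{Le th\'eor\`eme des idempotents dans $B(G)$}, Bull. Soc. Math.
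France \textbf{114} (1986), 215--223.

\bibitem{IS} M. Ilie and N. Spronk, \emph{Completely bounded homomorphisms of the Fourier
algebras}, J. Funct. Anal. \textbf{225} (2005), 480--499.

\bibitem{KP} A. Katavolos and V. I. Paulsen, \emph{On the ranges of bimodule projections},
Canad. Math. Bull. \textbf{48} (2005), 97--111.

\bibitem{Kon} S. V. Konyagin, \emph{On the Littlewood problem}, Izv. Akad. Nauk SSSR Ser.
Mat. \textbf{45} (1981), 243--265.

\bibitem{KS} S. V. Konyagin and I. D. Shkredov, \emph{A quantitative version of the
Beurling--Helson theorem}, Funct. Anal. Appl. \textbf{49} (2015), 110--121.

\bibitem{Lei} M. Leinert, \emph{Faltungsoperatoren auf gewissen diskreten Gruppen}, Studia
Math. \textbf{52} (1974), 149--158.

\bibitem{LZ} S. Li and I. Zadik, \emph{Functional inequalities from the fundamental limits
of Bayesian estimation}, arXiv:2611.05831.

\bibitem{Liv} L. Livshits, \emph{A note on $0$-$1$ Schur multipliers}, Linear Algebra Appl.
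\textbf{222} (1995), 15--22.

\bibitem{MPS} O. C. McGehee, L. Pigno and B. Smith, \emph{Hardy's inequality and the $L^1$
norm of exponential sums}, Ann. of Math. (2) \textbf{113} (1981), 613--618.

\bibitem{MPTT} A. McKee, R. Pourshahami, I. G. Todorov and L. Turowska, \emph{Central and
convolution Herz--Schur multipliers}, arXiv:2101.00244.

\bibitem{MTT} A. McKee, I. G. Todorov and L. Turowska, \emph{Herz--Schur multipliers of
dynamical systems}, Adv. Math. \textbf{331} (2018), 387--438.

\bibitem{San07} T. Sanders, \emph{The Littlewood--Gowers problem}, J. Anal. Math.
\textbf{101} (2007), 123--162.

\bibitem{San11} T. Sanders, \emph{A quantitative version of the non-abelian idempotent
theorem}, Geom. Funct. Anal. \textbf{21} (2011), 141--221.

\bibitem{San19} T. Sanders, \emph{Boolean functions with small spectral norm, revisited},
Math. Proc. Cambridge Philos. Soc. \textbf{167} (2019), 335--344.

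\bibitem{San20} T. Sanders, \emph{Bounds in Cohen's idempotent theorem}, J. Fourier Anal.
Appl. \textbf{26} (2020); arXiv:1610.07092.

\bibitem{Stan} A.-M. Popa Stan, \emph{On idempotents of completely bounded multipliers of
the Fourier algebra $A(G)$}, Indiana Univ. Math. J. \textbf{58} (2009), 523--535.

\end{thebibliography}

\end{document}
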